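\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\Om}{\Omega}
\renewcommand{\phi}{\varphi}
\newcommand{\loc}{_{\rm loc}}

\begin{document}

\title{Homogeneous $p$-harmonic maps and the failure of the
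$C^{p'}$ conjecture for systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract}.
For every $\eps>0$ and all sufficiently large $p$, we construct a
nonzero $p$-harmonic map $u:\R^n\to\R^n$, with $n\le p^2$, which is
homogeneous of degree $1+\al$, where $0<\al<\eps/(p-1)$.
Its stress $|\nabla u|^{p-2}\nabla u$ is not H\"older continuous with
exponent $\eps$.

This disproves the $C^{p'}$ regularity conjecture for the $p$-Poisson
system, already with zero right-hand side.
It also disproves the superquadratic part of the $C^1$-threshold
conjecture of Behn--Diening--Nowak.
}

\bigskip
\noindent
{\small \emph{Key words and phrases}:
$C^1$-threshold conjecture,
$C^{p'}$ conjecture,
Hermite equation,
H\"older exponent,
homogeneous solution,
$p$-harmonic map,
$p$-Laplace system,
shooting method.
}

\section{Introduction}

This paper concerns the H\"older exponent of the gradient for solutions of
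the $p$-Laplace system with $p>2$.
If $\Om\subset\R^n$ is open, then $u\in W^{1,p}\loc(\Om;\R^N)$ is a
\emph{$p$-harmonic map} if
\[
   \Delta_p u:=\Div(|\nabla u|^{p-2}\nabla u)=0
\]
in the sense of distributions, where $|\nabla u|$ is the Frobenius norm.
There is no constraint on the values of $u$, and by convexity these
maps are exactly the local minimizers of $\int|\nabla u|^p\,dx$.
The matrix field $|\nabla u|^{p-2}\nabla u$ is called the \emph{stress}.

Such maps have locally H\"older continuous gradients, by
Ural'tseva~\cite{Ural} for $N=1$ and by Uhlenbeck~\cite{Uhl} in general.
A natural guess for the exponent comes from the function $|x|^{p'}$,
$p'=p/(p-1)$, whose $p$-Laplacian is constant.
The \emph{$C^{p'}$ conjecture} asserts that
\begin{equation} \label{eq-conj-Cp}
   \Delta_p u\in L^\infty
   \quad\Longrightarrow\quad
   u\in C^{1,1/(p-1)}\loc .
\end{equation}
The related \emph{$C^1$-threshold conjecture} predicts, for $p>2$, that
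\begin{equation} \label{eq-conj-C1}
   \Delta_p u=0
   \quad\Longrightarrow\quad
   |\nabla u|^{p-2}\nabla u\in C^1 .
\end{equation}
They are stated for all $n\ge2$ and $N\ge1$ in
Behn--Diening--Nowak~\cite[Conjectures~1.4 and~1.1\,(b)]{BDN}.

For $N=1$ and $n=2$, the sharp regularity of $p$-harmonic functions was
found by Iwaniec--Manfredi~\cite{IM}, and \eqref{eq-conj-Cp} was proved by
Ara\'ujo--Teixeira--Urbano~\cite{ATU}.
Lee--Lee~\cite{LL} obtained \eqref{eq-conj-Cp} for $N=1$ in all dimensions
when $p$ is close to $2$, and proofs of the scalar conjecture
for all $p>2$ have just been announced in \cite{Cp1} and \cite{Cp2},
see also \cite[Section~1.8]{BDN}.

Less is known for systems.
Both conjectures were verified in \cite{BDN} for $n=2$, arbitrary $N$ and
$p\le7$.
The explicit homogeneous $p$-harmonic maps of
Balci--Behn--Diening--Storn~\cite{BBDS} are consistent with them.
The stronger conjecture of Balci--Diening--Weimar~\cite{BDW}, that
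$|\nabla u|^{(p-2)/2}\nabla u\in C^1$, is known to fail for $p<2$,
see \cite{BBDS} and Kauranen--Siltakoski~\cite{KS}, but those
counterexamples do not cover $p>2$.

We show that all three conjectures are false for systems with large $p$.
Given $\eps>0$, Theorem~\ref{thm-main} provides, for each sufficiently large
$p$, a dimension $n\le p^2$ and a homogeneous $p$-harmonic map
$u:\R^n\to\R^n$ such that
\[
   |\nabla u(x)|\simeq|x|^{\al},
   \quad\text{where } 0<\al<\frac{\eps}{p-1}.
\]
Thus the stress has no H\"older exponent at all which is valid for every
$p$, $n$ and $N$.
These consequences are collected in Corollary~\ref{cor-conj}.

Our maps have the form
\begin{equation} \label{eq-ansatz}
   u(x)=|x|^\al(g_1x',g_2x''),
   \quad x=(x',x'')\in\R^k\times\R^k,
\end{equation}
where $g=(g_1,g_2)$ only depends on $|x'|/|x''|$.
Separation of variables is a classical source of examples for the
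$p$-Laplacian, see e.g.\ Krol'~\cite{Krol} and Aronsson~\cite{Aron}, and the
symmetry in \eqref{eq-ansatz} is that of the join construction of
Smith~\cite{Smith}.
In Section~\ref{sect-ode} we reduce the problem to a system of ordinary
differential equations.

The main point is to let $p$ and $k$ tend to infinity together, with
$k\simeq p^2$.
This is done in Sections~\ref{sect-end} and~\ref{sect-limit}.
The limit is a free boundary problem, reminiscent of the mesa limit
for the porous medium equation in Caffarelli--Friedman~\cite{CF}.
Wherever the limit of $|\nabla u|^{p-2}$ is positive, $g$ is a constant unit
vector and this limit solves a Hermite equation with eigenvalue
$\al(p-1)/2$.
Between such intervals, $g$ runs along a chord of the unit disc.

If all these Hermite equations were the same, then the eigenvalue could not
be small, as in the inequality of Friedland--Hayman~\cite{FH}.
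However, the centre of the equation depends on the direction of $g$.
In Section~\ref{sect-Hermite} we use this to arrange three disjoint
intervals, each containing a long neighbourhood of its own centre.
A degree argument in Section~\ref{sect-main} then gives exact solutions for
finite $p$.

\section{Homogeneous $p$-harmonic maps}
\label{sect-ode}

Throughout the paper, $p>2$, $0<\sig<1$ and $k\ge2$ is an integer.
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for some constant $C$,
and $A\simeq B$ if also $B\lesssim A$.
We identify $\R^2$ with $\C$, and a dot always denotes the real inner
product. Let
\[
   m=p-2,\quad \al=\frac{2\sig}{p-1},\quad \la=1+\al,\quad
   \de=\frac{1}{2\sqrt{k-1}},\quad L=\frac{\pi}{4\de},
\]
and
\begin{equation} \label{eq-kappa}
   \mu=\la(2k-1+2\sig),\quad \ka=\de(\mu-2k+2).
\end{equation}
When $x'\ne0$ and $x''\ne0$, we introduce $r$, $\theta$ and $y$ by
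\[
   |x'|=r\cos\theta,\quad |x''|=r\sin\theta,\quad
   \theta=\tfrac14\pi-\de y,\quad |y|<L.
\]
Derivatives with respect to $y$ are denoted by primes. Put
\[
   E=\diag(\cos\theta,\sin\theta),\quad
   F=\diag(\sin\theta,-\cos\theta)
   \quad\text{and}\quad
   T=\frac{\tan 2\de y}{2\de}.
\]
Then $E'=\de F$, $F'=-\de E$ and $T=2\de(k-1)\cot2\theta$.

For $(g,J)\in(\R^2\times\R^2)\setminus\{0\}$, let
$U=|g|^2+4\de^2\la^2|Eg|^2$ and let $W$ be the unique positive root of
\begin{equation} \label{eq-W-root}
   W=U+4\de^2|J|^2W^{-m}.
\end{equation}
It depends smoothly on $(g,J,y,\sig)$, by the implicit function theorem.
We also let
\begin{equation} \label{eq-W}
   \ga=W^{m/2}\quad\text{and}\quad v=J/\ga,
   \quad\text{so that}\quad W=U+4\de^2|v|^2.
\end{equation}
The system to be studied is
\begin{equation} \label{eq-sys}
   g'=\de E^{-1}(v-Fg),\qquad
   J'=T(J-\ga Fg)-\ka\ga Eg.
\end{equation}
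It has two symmetries. If $(g,J)$ is a solution and $t>0$, then
$(tg,t^{p-1}J)$ is a solution, with $W$ replaced by $t^2W$.
Next, let $P(a_1,a_2)=(-a_2,-a_1)$.
Since $E(-y)=PE(y)P$, $F(-y)=-PF(y)P$ and $T$ is odd, also
\begin{equation} \label{eq-refl}
   y\longmapsto(Pg(-y),-PJ(-y))
\end{equation}
is a solution, with $W(y)$ replaced by $W(-y)$.

\begin{lem} \label{lem-global}
For nonzero initial data at a point in $(-L,L)$, the system \eqref{eq-sys}
has a unique solution on $(-L,L)$.
It never vanishes, and depends continuously on the data and on $\sig$.
\end{lem}

\begin{proof}
It is enough to exclude blow-up and vanishing on compact subintervals.
The constants in this proof may depend on the subinterval, $p$ and $k$.
By \eqref{eq-W-root}, $W^{(p-1)/2}\simeq X:=|g|^{p-1}+|J|$.
Moreover, $|g'|\lesssim W^{1/2}$ and $|J'|\lesssim W^{(p-1)/2}$, by
\eqref{eq-W} and \eqref{eq-sys}.
Hence $|X'|\lesssim X$ a.e., and Gronwall's lemma bounds $X$ from above and
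below.
\end{proof}

\begin{prop} \label{prop-reduction}
Let $(g,J)$ be a solution of \eqref{eq-sys} on $(-L,L)$ for which $W$ is
bounded. Then \eqref{eq-ansatz} defines a $p$-harmonic map
$u:\R^{2k}\to\R^{2k}$, and
\begin{equation} \label{eq-grad}
   |\nabla u|^2=(k-1)r^{2\al}W
   \quad\text{when } x'\ne0 \text{ and } x''\ne0.
\end{equation}
\end{prop}

\begin{proof}
Let $\Sigma=\{x:x'=0\text{ or }x''=0\}$ and $\phi=Eg$.
Then $\phi'=\de v$, i.e.\ $\partial_\theta\phi=-v$.
Outside $\Sigma$ we have
$u=r^\la(\phi_1\omega',\phi_2\omega'')$, where $\omega'=x'/|x'|$ and
$\omega''=x''/|x''|$. Note that
\[
   |\nabla\omega'|^2=\frac{k-1}{|x'|^2}
   \quad\text{and}\quad
   \Delta\omega'=-\frac{k-1}{|x'|^2}\,\omega',
\]
and that the gradients of the components of $\omega'$ are orthogonal to
$\nabla r$ and $\nabla\theta$. The same applies to $\omega''$. Thus
\[
   |\nabla u|^2=r^{2\al}\bigl(\la^2|\phi|^2+|v|^2+(k-1)|g|^2\bigr),
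\]
which is \eqref{eq-grad}.
So $|\nabla u|^m$ is a constant multiple of $r^{m\al}\ga$.

The Lebesgue measure has the density $r^{2k-1}w$ in these coordinates,
where $w=(\cos\theta\sin\theta)^{k-1}$.
Since $\la(\la+m\al+2k-2)=\mu$, the equation $\Delta_pu=0$ outside $\Sigma$
therefore reads
\[
   \partial_\theta(w\ga\,\partial_\theta\phi)
   =w\ga\bigl((k-1)E^{-2}-\mu\bigr)\phi.
\]
As $w'=-Tw$, this is the same as
\[
   J'-TJ=\de\ga\bigl((k-1)E^{-1}-\mu E\bigr)g.
\]
It is the second equation in \eqref{eq-sys}, because
$\de(k-1)(E^{-1}-2E)=-TF$.

Finally, $u$ and $\nabla u$ are bounded on bounded subsets of
$\R^{2k}\setminus\Sigma$.
Since $\Sigma$ has codimension $k\ge2$, there are smooth functions
$0\le\eta_j\le1$, vanishing near $\Sigma$, such that $\eta_j\to1$ a.e.\ and
$\nabla\eta_j\to0$ in $L^1\loc$.
Multiplying test functions by $\eta_j$ shows that
$u\in W^{1,\infty}\loc(\R^{2k};\R^{2k})$ and that $\Delta_pu=0$ in all of
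$\R^{2k}$.
\end{proof}

\section{Solutions near the endpoint}
\label{sect-end}

\emph{In the rest of the paper, $c>0$ is a fixed number, which will be
chosen in Section~\ref{sect-Hermite}, and
\begin{equation} \label{eq-k}
   k=\lceil(p/2c)^2\rceil+1.
\end{equation}
We only consider $p$ which are sufficiently large, depending on $c$.}

\medskip

It follows from \eqref{eq-kappa} and \eqref{eq-k} that
\begin{equation} \label{eq-param-lim}
   \de\to0,\quad m\de\to c,\quad \la\to1
   \quad\text{and}\quad \ka\to\sig/c,
   \quad\text{as }p\to\infty,
\end{equation}
uniformly in $\sig$.
All implicit constants in this section depend only on $c$.

We shall start our solutions close to the singular endpoint $L$, with
$g'=0$, and follow them towards $y=0$.
The following estimate is uniform in the starting point.

\begin{lem} \label{lem-end}
There is $Y\ge1$, depending only on $c$, with the following property.
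Let $\frac12L\le y_0<L$ and let $(g,J)$ be a solution of \eqref{eq-sys}
with $v=Fg$ at $y_0$. Then
\begin{equation} \label{eq-end}
   g\ne0\quad\text{and}\quad |v-Fg|\le\frac{Y}{y}|g|
   \quad\text{for }Y\le y\le y_0,
\end{equation}
and
\begin{equation} \label{eq-end-int}
   \int_Y^{y_0}\frac{|g'|}{|g|}\,dy\lesssim\de\log\frac1\de.
\end{equation}
\end{lem}

\begin{proof}
Let $Z=v-Fg$ and consider a point $y>0$ at which $|Z|\le|g|$.
There $g\ne0$, since $(g,J)\ne0$, and $|v|\le2|g|$.
Put $\zeta=|Z|/|g|$.
Because $1/\sin\theta\le2/\sin2\theta\le2+4\de T$, we have
\begin{equation} \label{eq-g'}
   |g'|\lesssim\de(1+\de T)\zeta|g|.
\end{equation}
The second equation in \eqref{eq-sys} can be written as
\begin{equation} \label{eq-v'}
   v'=TZ-\ka Eg-\frac{\ga'}{\ga}v.
\end{equation}
We differentiate \eqref{eq-W}, using $W'=2W\ga'/(m\ga)$, $(Eg)'=\de v$ and
\eqref{eq-v'}. This gives
\[
   \Bigl(\frac Wm+4\de^2|v|^2\Bigr)\frac{\ga'}{\ga}
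   =g\cdot g'+4\de^2\,v\cdot\bigl(TZ+(\de\la^2-\ka)Eg\bigr).
\]
As $W\ge|g|^2$ and $m\de\lesssim1$, we obtain
$|\ga'/\ga|\lesssim1+\de T\zeta$.
Since $Z'=v'+\de Eg-Fg'$, it now follows from \eqref{eq-g'} and
\eqref{eq-v'} that
\[
   |Z'-TZ|\lesssim(1+\de T\zeta)|g|.
\]
Using \eqref{eq-g'} again, and that $\de$ is small, we find $Y\ge1$,
depending only on $c$, such that
\begin{equation} \label{eq-zeta}
   \zeta'\ge\tfrac12(T\zeta-Y)
   \quad\text{whenever } y>0 \text{ and } 0<\zeta\le1.
\end{equation}

On $[Y,y_0]$ we have $T>y$ and so $Y/T<1$. Also $\zeta(y_0)=0$.
If $\zeta<Y/T$ failed somewhere in $[Y,y_0]$, there would be a largest point
at which $\zeta=Y/T$, with $\zeta<Y/T$ to the right of it.
This is impossible, since $\zeta'\ge0>(Y/T)'$ at that point, by
\eqref{eq-zeta}.
Hence $\zeta<Y/T$ on $[Y,y_0]$, which proves \eqref{eq-end}.
Inserting this into \eqref{eq-g'} gives $|g'|/|g|\lesssim\de/y+\de^2$, and
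\eqref{eq-end-int} follows.
\end{proof}

\begin{deff} \label{def-normalized}
Let $\chi\in\R$ and $\frac12L\le y_0<L$.
The \emph{normalized solution} with parameters $(p,\sig,\chi,y_0)$ is the
solution of \eqref{eq-sys} for which $g(y_0)$ is a positive multiple of
$e^{i\chi}$, $v=Fg$ at $y_0$, and $W(Y)=1$.
\end{deff}

Note that $g(y_0)$ and $v(y_0)$ determine $J(y_0)$ through \eqref{eq-W}.
By Lemma~\ref{lem-global} and the scaling symmetry, the normalized solution
exists, is unique and depends continuously on $(\sig,\chi)$.
By \eqref{eq-end}, $1=W(Y)=(1+O(\de^2))|g(Y)|^2$, and so
\eqref{eq-end-int} yields
\begin{equation} \label{eq-g-end}
   |g-e^{i\chi}|\lesssim\de\log\frac1\de
   \quad\text{on }[Y,y_0].
\end{equation}

\section{The limit as $p\to\infty$}
\label{sect-limit}

We are now in a position to pass to the limit in \eqref{eq-sys}.
Let $S=\diag(1,-1)$, which is complex conjugation.

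\begin{prop} \label{prop-limit}
Consider a sequence of normalized solutions along which $p\to\infty$, the
second and third parameters converge to $\sig\in(0,1)$ and $\chi$, and $y_0$
is arbitrary.
Then a subsequence of $(g,J,\ga)$ converges locally uniformly on
$[0,\infty)$ to a locally Lipschitz triple $(h,Q,\Ga)$, with $|h|\le1$,
$\Ga\ge0$ and $\Ga+|Q|>0$. It has the following properties\/\textup{:}
\begin{enumerate}
\item \label{l-Q}
Everywhere,
$Q'=yQ-2^{-1/2}\,\Ga\,(ySh+\sig h/c)$.
\item \label{l-pos}
Where $\Ga>0$, we have $|h|=1$, $h'=0$ and
$\Ga'=c\,h\cdot(\sqrt2\,Q-\Ga Sh)$.
\item \label{l-chord}
Where $Q\ne0$, we have
\[
   h'=\sqrt{\frac{1-|h|^2}{2}}\,\frac{Q}{|Q|}.
\]
\item \label{l-cross}
On every compact interval where $Q\ne0$, the function
\[
   \Theta=\sqrt{1-|h|^2}-\frac{\Ga}{2c|Q|}
   \quad\text{is Lipschitz, and}\quad
   \Theta'=-\frac{h\cdot Q}{\sqrt2\,|Q|}+O(\Ga)\quad\text{a.e.}
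\]
\item \label{l-infty}
On $[Y,\infty)$, we have $\Ga>0$, $h=e^{i\chi}$ and
$|\sqrt2\,Q-\Ga Sh|\le\sqrt2\,Y\Ga/y$.
\end{enumerate}
\end{prop}

The equation in \ref{l-chord} does not determine when $h$ leaves the unit
circle. That information is contained in \ref{l-cross}.

\begin{proof}
Fix $R>Y$ and allow the implicit constants to depend also on $R$.
On $[0,R]$ we have $T\to y$ uniformly, while $\sqrt2\,E$ differs from the
identity, and $\sqrt2\,F$ from $S$, by $O(\de)$.
Let
\[
   G=U^{m/2}\le\ga\quad\text{and}\quad M=G+|J|.
\]

We first work on the largest interval in $[0,R]$ which contains $Y$ and on
which $\frac12\le W\le2$. There $|g|\lesssim1$ and $\de|v|\lesssim1$.
If $|J|\le\ga$, then $|v|\le1$ and
$G/\ga\ge(1-8\de^2)^{m/2}\ge\frac12$.
Thus $\ga\le2M$ in any case, and $|J'|\lesssim M$ by \eqref{eq-sys}.
Furthermore,
\begin{align}
   U'&=2g\cdot g'+8\de^3\la^2Eg\cdot v \nonumber\\
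   &=2\de\,g\cdot(\sqrt2\,v-Sg)+O(\de^2(1+|v|)). \label{eq-U'}
\end{align}
Since $U^{m/2-1}\le W^{m/2-1}\le2\ga$, this implies that
$|G'|\lesssim\ga(1+|v|)\lesssim M$.
At $Y$ we have $\ga=1$ and $|v|\le2$, so $\frac12\le M(Y)\le3$.
Gronwall's lemma now shows that $M\simeq1$.
As $\frac12\ga\le M\le\ga(1+|v|)\lesssim\ga/\de$, we get
\[
   \de\lesssim\ga\lesssim1
   \quad\text{and hence}\quad
   W=\ga^{2/m}=1+O\Bigl(\de\log\frac1\de\Bigr).
\]
For large $p$, the interval under consideration is therefore all of $[0,R]$.

We have shown that $g$, $J$ and $G$ are uniformly bounded and uniformly
Lipschitz on $[0,R]$.
Where $\ga\ge\de^{1/3}$, we have $W-U\lesssim\de^{4/3}$ and so
$G/\ga=1+O(\de^{1/3})$. Elsewhere, $0\le G\le\ga<\de^{1/3}$.
Thus $\ga-G\to0$ uniformly.
Ascoli's theorem and a diagonal argument provide a convergent
subsequence. Its limit satisfies $|h|\le1$ and $\Ga+|Q|>0$, because
$|g|^2\le W\to1$ and $M\simeq1$.

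\ref{l-Q} This follows from \eqref{eq-sys} and \eqref{eq-param-lim}.

\ref{l-pos} On compact intervals where $\Ga>0$, $v\to Q/\Ga$ uniformly.
Hence $g'\to0$ and $|g|^2=W+O(\de^2)\to1$.
The formula for $\Ga'$ follows from $G'=\frac12mGU'/U$ and \eqref{eq-U'}.

\ref{l-chord} Consider a compact interval where $Q\ne0$, on which the
constants may now also depend. Let
\[
   d=2\de|v|=\frac{2\de|J|}{\ga}=\sqrt{W-U}.
\]
Then $d\to\sqrt{1-|h|^2}$ uniformly, and
$g'=2^{-1/2}d\,J/|J|+O(\de)$ by \eqref{eq-sys}.

\ref{l-cross} On the same interval, $\ga'/\ga=-d'/d+O(1)$ and therefore
\[
   U'=W'-2dd'=-2dd'\Bigl(1+\frac{W}{md^2}\Bigr)+O(\de).
\]
On the other hand, $U'=\sqrt2\,d\,g\cdot J/|J|+O(\de)$, by \eqref{eq-U'}.
Since $\de/d\lesssim\ga$, comparing these two expressions gives
\[
   d'\Bigl(1+\frac{W}{md^2}\Bigr)=-\frac{g\cdot J}{\sqrt2\,|J|}+O(\ga).
\]
The right-hand side is bounded and $W\to1$ uniformly. Consequently,
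\[
   \Bigl(d-\frac1{md}\Bigr)'=d'\Bigl(1+\frac{1}{md^2}\Bigr)
   =-\frac{g\cdot J}{\sqrt2\,|J|}+O(\ga)+o(1),
\]
uniformly on the interval.
As $1/(md)=\ga/(2m\de|J|)$, the functions $d-1/(md)$ converge uniformly to
$\Theta$, and \ref{l-cross} follows.

\ref{l-infty} The last two assertions follow from \eqref{eq-g-end} and
\eqref{eq-end}. In particular, $Q$ would vanish at any zero of $\Ga$ in
$[Y,\infty)$, and so there is no such zero.
\end{proof}

The limit equations are linear where $\Ga>0$. Let
\[
   I=\sqrt2\,Q-\Ga Sh\quad\text{and}\quad\rho(y)=e^{-y^2/2}.
\]

\begin{cor} \label{cor-linear}
On every interval where $\Ga>0$, $h$ is a constant unit vector,
\begin{equation} \label{eq-I}
   \Ga'=c\,h\cdot I,\qquad
   (\rho I)'=-\rho\Bigl(\frac\sig c\,\Ga h+\Ga'Sh\Bigr),
\end{equation}
and
\begin{equation} \label{eq-Hermite-shift}
   \Ga''-(y-c\,h\cdot Sh)\Ga'+\sig\Ga=0.
\end{equation}
\end{cor}

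\begin{proof}
The equations \eqref{eq-I} are \ref{l-pos} and \ref{l-Q} in
Proposition~\ref{prop-limit}, written in terms of $I$.
Taking the inner product of the second one with $ch$ gives
\eqref{eq-Hermite-shift}.
\end{proof}

\section{Hermite functions and the limit problem}
\label{sect-Hermite}

In this section we solve the limit problem for a suitable range of
parameters. We need two classical solutions of the Hermite equation, namely
\[
   H_\sig(y)=\int_0^\infty\bigl(1-e^{-yt-t^2/2}\bigr)\frac{dt}{t^{1+\sig}}
   \quad\text{and}\quad
   K_\sig(y)=H_\sig(y)+H_\sig(-y).
\]

\begin{lem} \label{lem-Hermite}
Both $H_\sig$ and $K_\sig$ solve $f''-yf'+\sig f=0$, and $H_\sig'$ is
bounded on $[0,\infty)$.
There are $z_H(\sig),z_K(\sig)>0$ such that $H_\sig(y)$ has the sign of
$y+z_H(\sig)$, and $K_\sig(y)$ has the sign of $z_K(\sig)-|y|$.
Moreover, $z_H$ and $z_K$ are continuous on $(0,1)$ and tend to $\infty$ as
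$\sig\to0$.
\end{lem}

\begin{proof}
The derivative
$H_\sig'(y)=\int_0^\infty e^{-yt-t^2/2}t^{-\sig}\,dt$ is positive and
strictly decreasing. An integration by parts gives
\[
   H_\sig''-yH_\sig'
   =\int_0^\infty t^{-\sig}\,\partial_t\bigl(e^{-yt-t^2/2}-1\bigr)\,dt
   =-\sig H_\sig.
\]
The equation is invariant under $y\mapsto-y$, so $K_\sig$ solves it as well.
Both functions are strictly concave and positive at $0$, $H_\sig$ is
increasing and $K_\sig$ is even. This gives $z_H$ and $z_K$, which are
continuous since the zeros are simple.
Finally, splitting the integral at $t=1$ shows that $\sig H_\sig\to1$
locally uniformly as $\sig\to0$.
\end{proof}

We can now choose $c$. Let $\eps>0$ be given, and put
\[
   \ell(\sig)=z_H(\sig)+z_K(\sig)+\sqrt2\,\pi.
\]
Fix $0<\sig_2<\min\{\frac12\eps,\frac18\}$ such that $z_H>4$ and $z_K>4$ on
$(0,\sig_2]$.
Let $\sig_1$ be the largest $\sig<\sig_2$ for which
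$\ell(\sig)=\ell(\sig_2)+4$, and define $c$ by
\[
   c\cos\tfrac16\pi=\ell(\sig_2)+2.
\]
Note that $c>14$. The parameters will be taken from the rectangle
\[
   \mathcal R=\Bigl\{(\sig,\chi):\sig_1\le\sig\le\sig_2\text{ and }
      \Bigl|\chi-\frac\pi{12}\Bigr|\le\frac1{2c}\Bigr\}.
\]
For $(\sig,\chi)\in\mathcal R$, we have $0<\chi<\frac14\pi$, and we let
\[
   y_1=c\cos2\chi-z_H(\sig)\quad\text{and}\quad y_2=y_1-\sqrt2\,\pi.
\]
Then $y_2-z_K(\sig)=c\cos2\chi-\ell(\sig)$ differs by at most $1$ from
$\ell(\sig_2)+2-\ell(\sig)$. Hence $y_2\ge z_K(\sig)-3>1$ in $\mathcal R$,
and
\begin{equation} \label{eq-y2}
   y_2<z_K(\sig)\quad\text{if }\sig=\sig_1,
   \qquad
   y_2>z_K(\sig)\quad\text{if }\sig=\sig_2.
\end{equation}

\begin{prop} \label{prop-signs}
Let $(h,Q,\Ga)$ be as in Proposition~\ref{prop-limit}, with
$(\sig,\chi)\in\mathcal R$. Then the following are true\/\textup{:}
\begin{enumerate}
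\item \label{s-chi}
If $\chi=\frac1{12}\pi\pm1/(2c)$, then $\pm(h_1(0)+h_2(0))>0$.
\item \label{s-sig}
If $h_1(0)+h_2(0)=0$, then $Q_2(0)-Q_1(0)$ is negative when $\sig=\sig_1$
and positive when $\sig=\sig_2$.
\end{enumerate}
\end{prop}

\begin{proof}
We follow the solution from $\infty$ to $0$ through three intervals.

1.\ \emph{The interval $(y_1,\infty)$.}
On the unbounded component of $\{y>0:\Ga(y)>0\}$, we have $h=e^{i\chi}$,
and both $\Ga$ and $H_\sig(y-c\cos2\chi)$ solve \eqref{eq-Hermite-shift}.
By Proposition~\ref{prop-limit}\,\ref{l-infty},
$|\Ga'|\le c|I|\lesssim\Ga/y$ for $y\ge Y$, so $\Ga$, $\Ga'$ and $I$ grow at
most polynomially.
The Wronskian of the two solutions is a constant multiple of
$e^{(y-c\cos2\chi)^2/2}$ and must therefore vanish.
Thus $\Ga$ is a positive multiple of $H_\sig(y-c\cos2\chi)$, the component
is $(y_1,\infty)$, and $\Ga(y_1)=0$.
Integrating \eqref{eq-I} shows that
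\[
   \sqrt2\,\rho(y_1)Q(y_1)=ae^{i\chi}+be^{-i\chi},
\]
where
\[
   a=\frac\sig c\int_{y_1}^\infty\rho\Ga\,dy
   \quad\text{and}\quad
   b=\int_{y_1}^\infty\rho\Ga'\,dy=\int_{y_1}^\infty y\rho\Ga\,dy.
\]
Since $y_1>1$, we have $0<a/b\le\sig/c$. Hence $Q(y_1)\ne0$ and
\begin{equation} \label{eq-beta}
   \nu:=\frac{Q(y_1)}{|Q(y_1)|}=e^{i(\beta-\chi)},
   \quad\text{where } 0<\beta\le\frac ab\le\frac1{8c}.
\end{equation}
In particular, $s_0:=h(y_1)\cdot\nu=\cos(2\chi-\beta)>0$.

2.\ \emph{The interval $(y_2,y_1)$.}
We have $\Theta(y_1)=0$, and $\Theta$ is strictly decreasing near $y_1$, by
Proposition~\ref{prop-limit}\,\ref{l-cross}.
So $\Theta>0$, and thus $|h|<1$, immediately to the left of $y_1$.
Consider the largest open interval in $(0,y_1)$ which ends at $y_1$ and on
which $|h|<1$.
There $\Ga=0$ and $Q'=yQ$, by \ref{l-pos} and \ref{l-Q} in
Proposition~\ref{prop-limit}, so $Q/|Q|=\nu$.
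By part~\ref{l-chord} of the same proposition,
\[
   h=h(y_1)+(s-s_0)\nu,
   \quad\text{where } |s|<s_0 \text{ and } s'=\sqrt{\frac{s_0^2-s^2}{2}}.
\]
It follows that $\arccos(s/s_0)=(y_1-y)/\sqrt2$.
As $y_2>0$, the interval is exactly $(y_2,y_1)$.
At its left endpoint, $\Ga=0$, $Q$ is a positive multiple of $\nu$,
$h\cdot\nu=-s_0$ and
\begin{equation} \label{eq-h-y2}
   h(y_2)=-\nu^2\,\overline{h(y_1)}=e^{i(3\pi/4+\psi)},
   \quad\text{where }\psi=2\beta-3\Bigl(\chi-\frac\pi{12}\Bigr).
\end{equation}
Note that $|\psi|<2/c$, by \eqref{eq-beta}.

3.\ \emph{The interval $[0,y_2)$.}
Now $\Theta(y_2)=0$ and $\Theta$ is strictly increasing near $y_2$.
So $\Theta<0$, and thus $\Ga>0$, immediately to the left of $y_2$.
As long as $\Ga$ stays positive, $h=h(y_2)$ and $\Ga$ solves
\eqref{eq-Hermite-shift} with
\[
   |c\,h\cdot Sh|=|c\sin2\psi|<4<z_H(\sig).
\]
This equation has the solution $H_\sig(y-c\sin2\psi)$, which is positive on
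$[0,\infty)$.
By Sturm's separation theorem, $\Ga$ cannot reach a second zero in
$[0,y_2]$. Hence $\Ga>0$ and $h=h(y_2)$ on all of $[0,y_2)$.

It now follows from \eqref{eq-h-y2} that $h_1(0)+h_2(0)=-\sqrt2\sin\psi$.
If $\chi=\frac1{12}\pi\pm1/(2c)$, then $\psi=2\beta\mp3/(2c)$, and
\eqref{eq-beta} gives \ref{s-chi}.

If $h_1(0)+h_2(0)=0$, then $\psi=0$, so $h=(-1,1)/\sqrt2$ and $h\cdot Sh=0$
on $[0,y_2]$.
Thus $\Ga$ and $K_\sig$ solve the same equation there, and
$\rho(K_\sig\Ga'-K_\sig'\Ga)$ is constant. This yields
\[
   c(Q_2(0)-Q_1(0))=\Ga'(0)
   =\frac{\rho(y_2)K_\sig(y_2)}{K_\sig(0)}\,\Ga'(y_2),
\]
where the left derivative $\Ga'(y_2)$ is negative.
Together with \eqref{eq-y2} and Lemma~\ref{lem-Hermite}, this proves
\ref{s-sig}.
\end{proof}

\section{The $C^{p'}$ conjecture fails for systems}
\label{sect-main}

\begin{thm} \label{thm-main}
For every $\eps>0$ there is $p_0>2$ with the following property.
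For each $p\ge p_0$, there are an even integer $n\le p^2$, an exponent
\[
   0<\al<\frac{\eps}{p-1}
\]
and a $p$-harmonic map $u:\R^n\to\R^n$ such that $u(tx)=t^{1+\al}u(x)$ for
all $t>0$, and $|\nabla u(x)|\simeq|x|^\al$ with comparison constants
independent of $x$.
\end{thm}

\begin{proof}
Choose $c$ and $\mathcal R$ as in Section~\ref{sect-Hermite}, and $k$ as in
\eqref{eq-k}.
For given $p$ and $y_0$, define the continuous map
$\Psi:\mathcal R\to\R^2$ by
\[
   \Psi(\sig,\chi)=\bigl(J_2(0)-J_1(0),\;g_1(0)+g_2(0)\bigr),
\]
where $(g,J)$ is the normalized solution with parameters
$(p,\sig,\chi,y_0)$.
We claim that there is $p_0$ such that, for all $p\ge p_0$ and all
$y_0\in[\frac12L,L)$,
\begin{align}
   \pm\Psi_2&>0&&\text{if }\chi=\tfrac1{12}\pi\pm1/(2c),
   \label{eq-side-1}\\
   (-1)^j\Psi_1&>0&&\text{if }\Psi_2=0\text{ and }\sig=\sig_j,\ j=1,2.
   \label{eq-side-2}
\end{align}
Otherwise, one of these conditions would fail on one and the same side of
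$\mathcal R$ along a sequence with $p\to\infty$ and with $(\sig,\chi)$
convergent.
The limit provided by Proposition~\ref{prop-limit} would then contradict
Proposition~\ref{prop-signs}.

Fix $p\ge p_0$.
First deform $\Psi_1$ linearly into $\sig-\frac12(\sig_1+\sig_2)$, keeping
$\Psi_2$ fixed, and then deform $\Psi_2$ linearly into
$\chi-\frac1{12}\pi$.
By \eqref{eq-side-1} and \eqref{eq-side-2}, no zero appears on
$\partial\mathcal R$ during these homotopies.
Hence $\Psi$ has Brouwer degree $1$ with respect to the origin.
For every $y_0\in[\frac12L,L)$, we thus obtain a normalized solution with
$(\sig,\chi)\in\mathcal R$ and
\begin{equation} \label{eq-sym}
   g(0)=Pg(0),\qquad J(0)=-PJ(0).
\end{equation}
By \eqref{eq-end} and \eqref{eq-g-end}, provided that $p_0$ is large enough,
it satisfies
\begin{equation} \label{eq-bounds}
   \tfrac12\le|g|\le2\quad\text{and}\quad|v|\le4
\end{equation}
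on $[Y,y_0]$.

Now let $y_0\to L$, with $p$ still fixed.
Since $W(Y)=1$, the data $(g(Y),J(Y))$ lie in a compact set not containing
the origin. Along a suitable sequence, these data and $\sig$ converge.
By Lemma~\ref{lem-global}, the limit is a solution of \eqref{eq-sys} on
$(-L,L)$, for some $\sig\in[\sig_1,\sig_2]$, which satisfies \eqref{eq-sym},
and satisfies \eqref{eq-bounds} on $[Y,L)$.
In particular, $W$ is bounded and bounded away from zero on $[0,L)$.
By \eqref{eq-sym} and uniqueness, the solution coincides with its reflection
\eqref{eq-refl}. So $W$ is even and $W\simeq1$ on $(-L,L)$.

Proposition~\ref{prop-reduction} now gives a $p$-harmonic map in dimension
$n=2k\le p^2$, which is homogeneous of degree $1+\al$, where
$0<\al=2\sig/(p-1)<\eps/(p-1)$.
The estimate for $|\nabla u|$ follows from \eqref{eq-grad}.
It extends to the points where $x'=0$ or $x''=0$, since $\nabla u$ is
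continuous by Uhlenbeck~\cite{Uhl}.
\end{proof}

\begin{cor} \label{cor-conj}
Let $0<\eps<1$. For every sufficiently large $p$, there are $n\le p^2$ and a
$p$-harmonic map $u:\R^n\to\R^n$ for which the following hold in every
neighbourhood of the origin\/\textup{:}
\begin{enumerate}
\item
$u\notin C^{1,\eps/(p-1)}$. In particular, \eqref{eq-conj-Cp} fails.
\item
$|\nabla u|^{p-2}\nabla u\notin C^{0,\eps}$. In particular,
\eqref{eq-conj-C1} fails.
\item
$|\nabla u|^{(p-2)/2}\nabla u\notin C^{0,\eps}$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $u$ from Theorem~\ref{thm-main}.
Then $\nabla u$ and the two other fields vanish at the origin, and their
norms are comparable to $|x|^\al$, $|x|^{(p-1)\al}$ and $|x|^{p\al/2}$,
respectively. It remains to note that $\frac12p\al<(p-1)\al<\eps$.
\end{proof}

\begin{remark}
Let $\al(n,N;p)$ be the supremum of all $a$ such that
$|\nabla u(x)|=O(|x-x_0|^a)$ at every critical point $x_0$ of every
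$p$-harmonic map from an open subset of $\R^n$ to $\R^N$.
Behn--Diening--Nowak~\cite[Section~1.4]{BDN} ask whether $\al(n,N;p)/p'$ is
a concave function of $1/p\in(0,1)$ for all $n$ and $N$.
As they observe, this would imply that $\al(n,N;p)\ge1/(p-1)$ for $p>2$,
because $\al(n,N;2)=1$.
Theorem~\ref{thm-main} therefore answers their question in the negative.
\end{remark}

\begin{remark}
Since the proof uses compactness, it gives no explicit value of $p_0$.
It does not determine the smallest dimensions in which \eqref{eq-conj-Cp}
and \eqref{eq-conj-C1} fail.
Nor does it address part~(a) of Conjecture~1.1 in \cite{BDN}, which predicts
that $\nabla u\in C^1$ when $1<p\le2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ATU}
{\sc Ara\'ujo, D. J., Teixeira, E. V.} and {\sc Urbano, J. M.},
A proof of the $C^{p'}$-regularity conjecture in the plane,
{\it Adv. Math.} {\bf 316} (2017), 541--553.

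\bibitem{Aron}
{\sc Aronsson, G.},
Construction of singular solutions to the $p$-harmonic equation and its
limit equation for $p=\infty$,
{\it Manuscripta Math.} {\bf 56} (1986), 135--158.

\bibitem{BBDS}
{\sc Balci, A. Kh., Behn, L., Diening, L.} and {\sc Storn, J.},
Examples of $p$-harmonic maps, {\it Preprint}, 2025.

\bibitem{BDW}
{\sc Balci, A. Kh., Diening, L.} and {\sc Weimar, M.},
Higher order Calder\'on--Zygmund estimates for the $p$-Laplace equation,
{\it J. Differential Equations} {\bf 268} (2020), 590--635.

\bibitem{BDN}
{\sc Behn, L., Diening, L.} and {\sc Nowak, S.},
On gradient regularity of $p$-harmonic functions and the
$C^{p'}$-conjecture, {\it Preprint}, 2026. {\tt arXiv:2612.21231}.

\bibitem{CF}
{\sc Caffarelli, L. A.} and {\sc Friedman, A.},
Asymptotic behavior of solutions of $u_t=\Delta u^m$ as $m\to\infty$,
{\it Indiana Univ. Math. J.} {\bf 36} (1987), 711--728.

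\bibitem{FH}
{\sc Friedland, S.} and {\sc Hayman, W. K.},
Eigenvalue inequalities for the Dirichlet problem on spheres and the growth
of subharmonic functions,
{\it Comment. Math. Helv.} {\bf 51} (1976), 133--161.

\bibitem{IM}
{\sc Iwaniec, T.} and {\sc Manfredi, J. J.},
Regularity of $p$-harmonic functions on the plane,
{\it Rev. Mat. Iberoam.} {\bf 5} (1989), 1--19.

\bibitem{KS}
{\sc Kauranen, E.} and {\sc Siltakoski, J.},
Entire $p$-harmonic functions with an isolated critical point and failure of
$C^1$-regularity of the natural gradient,
{\it Preprint}, 2026. {\tt arXiv:2609.29122}.

\bibitem{Krol}
{\sc Krol', I. N.},
The behavior of the solutions of a certain quasilinear equation near zero
cusps of the boundary,
{\it Trudy Mat. Inst. Steklov.} {\bf 125} (1973), 140--146 (Russian).

\bibitem{LL}
{\sc Lee, S.-C.} and {\sc Lee, T.},
The $C^{p'}$-regularity conjecture near $p=2$,
{\it Preprint}, 2026. {\tt arXiv:2609.09966}.

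\bibitem{Smith}
{\sc Smith, R. T.},
Harmonic mappings of spheres,
{\it Amer. J. Math.} {\bf 97} (1975), 364--385.

\bibitem{Uhl}
{\sc Uhlenbeck, K.},
Regularity for a class of non-linear elliptic systems,
{\it Acta Math.} {\bf 138} (1977), 219--240.

\bibitem{Ural}
{\sc Ural'tseva, N. N.},
Degenerate quasilinear elliptic systems,
{\it Zap. Nauchn. Sem. Leningrad. Otdel. Mat. Inst. Steklov.} {\bf 7}
(1968), 184--222 (Russian).

\bibitem{Cp1}
Proof of the $C^{p'}$-regularity conjecture,
{\it Preprint}, 2026. {\tt arXiv:2612.21067}.

\bibitem{Cp2}
The $C^{p'}$-regularity conjecture and the strict H\"older exponent gap,
{\it Preprint}, 2026. {\tt arXiv:2612.14421}.

\end{thebibliography}

\end{document}
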